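# Exact Critical Exponents and Exponentially Small Flux at Every Resonance of the Oval Billiard

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how chaos appears at every resonance of the oval billiard $R(\theta)=1+\epsilon\cos(p\theta)$. For each harmonic $p$ and each rotation number $m/q$, we prove that a chaotic layer exists for all small $\epsilon$. Its width in the reflection angle is asymptotic to a positive constant times $\epsilon^{N/2}$, where $N=q/\gcd(p,q)$. The exponent $1/2$ is therefore the first member of an infinite family. The flux across the two sides of the layer is asymptotic to $\Theta_\pm h^{\pm\beta}e^{-\pi^2/(Nh)}$, where $h\propto\epsilon^{N/2}$ is the Lyapunov exponent of the resonant orbit and $\beta$ is explicit. We prove that the constants $\Theta_\pm$ never vanish. Both laws rest on one property: in a complex limit, the reflection law is generated by a power series with non-negative coefficients. No genericity assumption or numerical input is used.

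---

The deformed circular billiard is among the simplest systems in which integrability gives way to chaos. For the oval with $p=2$, Leonel *et al.* [1,2] measured a dispersion $\omega_{\rm rms,sat}\sim\epsilon^{0.507(2)}$ in the chaotic layer around the diameters. They proposed a second-order transition with the universal exponent $1/2$. De Almeida and Leonel [3] reported $0.500(7)$ for $p=4$. They noted that only periods dividing $p$ resonate at first order [4], and left the scaling for odd harmonics open. Does every resonance produce a chaotic layer? Which exponent does it have? How much transport does it allow?

Two difficulties stand in the way. First, most resonances open only at high order in $\epsilon$. Koudjinan and Ramírez-Ros [5] proved that resonant caustics survive polynomial deformations up to an explicit order, and described it as a challenge to show that the next coefficient is nonzero. Second, the splitting of separatrices is exponentially small [6]. Asymptotic formulas are known for the standard map [7,8], its generalisations [9] and rapidly forced flows [10,11], but each contains a Stokes constant that might vanish. Generic analytic convex billiards are chaotic [12], which says nothing about a given table. For nearly circular tables, the asymptotic formulas we know of are numerical [13].

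Here we overcome both difficulties for the oval. Fix $p\ge1$ and coprime integers $0<m<q$, and put

$$
\alpha_0=\frac{\pi m}{q},\qquad N=\frac{q}{\gcd(p,q)},\qquad \nu=pN,\qquad \beta=\frac{2\pi\cot\alpha_0}{3pN^2}.
$$

Let $\alpha$ be the angle between the trajectory and the tangent. The *layer* of a chain of hyperbolic periodic points is the closure of their stable and unstable manifolds. Its *width* $\Delta$ is the largest difference in $\alpha$ between two of its points with the same $\theta$. A *lobe* is the region enclosed by the two manifolds between consecutive primary intersections. Its area, in the invariant measure, is the flux across the broken separatrix [14]. We write $\simeq$ when a ratio tends to $1$ as $\epsilon\to0$.

**Theorem.** *For all sufficiently small $\epsilon>0$, the billiard has a chain of $\nu$ hyperbolic periodic points of rotation number $m/q$. Let $h$ be their Lyapunov exponent per collision.*

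*(i) There is a number $f_N\ge4\sin^2\alpha_0$, given by the finite recursion (8), such that*

$$
h\simeq\sqrt{2\nu f_N}\,(\epsilon/2)^{N/2},\qquad \Delta\simeq 2h/\nu. \tag{1}
$$

*(ii) The manifolds of neighbouring points intersect transversally on the upper and on the lower side of the chain, so the layer contains a horseshoe. The lobes on the two sides have areas*

$$
\mathcal A_\pm\simeq\Theta_\pm\,h^{\pm\beta}\,e^{-\pi^2/(Nh)}, \tag{2}
$$

*where $\Theta_\pm$ are strictly positive constants depending only on $p,m,q$.*

The passage to a complex limit map follows Lazutkin [7] and Gelfreich [8]. Positivity of series coefficients is familiar from the semistandard map [15]. Borel transforms were brought to separatrix splitting in Ref. [16], and their positivity was used for other systems in Refs. [17–19]. Power prefactors of logarithmic origin occur in Refs. [10,11], and unequal inner and outer splittings in Ref. [20]. Our contribution is the positive form (7) of the reflection law, and its use at resonances of all orders.

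We begin with the model. After a rotation of the table by $\pi/p$,

$$
R=1-y-\tilde y,\qquad y=\delta e^{ip\theta},\qquad \tilde y=\delta e^{-ip\theta},\qquad \delta=\epsilon/2 .
$$

The momentum conjugate to $\theta$ is $I=\cos\alpha_0-(R^2+R_\theta^2)^{1/2}\cos\alpha$. The collision map $B$ is exact symplectic, being generated by the chord length. By the implicit function theorem it has the form

$$
\theta\mapsto\theta+2\alpha_0+B_1(I,y,\tilde y),\qquad I\mapsto I+B_2(I,y,\tilde y). \tag{3}
$$

Here $B_1,B_2$ are holomorphic near $0\in\mathbb C^3$, with $B_1(0)=0$ and $B_2(I,0,0)=0$. The map is reversed by $S(\theta,I)=(-\theta,I)$.

We identify $\theta$ modulo $2\pi/p$ and put $\zeta=e^{2i\alpha_0}$. The rotation $\mathcal R$ by $2\alpha_0$ multiplies $y$ by $\lambda=\zeta^p$, a primitive $N$th root of unity. The symmetry $(\theta,\alpha)\mapsto(-\theta,\pi-\alpha)$ exchanges $m$ with $q-m$, the two sides of the chain, and $\beta$ with $-\beta$. It therefore suffices to treat the upper side.

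Give $I$ weight 1 and $y,\tilde y$ weight 2. The Poisson bracket of terms of weights $k,l\ge2$ has weight $k+l-1$, so the Birkhoff–Takens normalisation [21] proceeds weight by weight. A Hamiltonian monomial $I^ny^k\tilde y^l$ is removed, with divisor $\lambda^{k-l}-1$, unless $N$ divides $k-l$. For any $K$ this gives a real symplectic change of variables $\mathcal C$ such that

$$
G=\mathcal C^{-1}B\,\mathcal C=\mathcal R\Phi+O\big((|I|+|y|+|\tilde y|)^K\big). \tag{4}
$$

The change $\mathcal C$ has the form (3) without the rotation. It commutes with $S$ and is the identity at $y=\tilde y=0$. The map $\Phi$ is the time-one flow of a real polynomial $H(I,V,\delta^2)$, where $V=y^N+\tilde y^N=2\delta^N\cos x$ and $x=\nu\theta$. We write

$$
H(I,V,0)=\tfrac12aI^2+\tfrac13a_3I^3-(b+b_1I)V+\cdots . \tag{5}
$$

The circular billiard gives $a=2/\sin\alpha_0$ and $a_3=-\cos\alpha_0/\sin^3\alpha_0$. We fix $K$ large in terms of $N$.

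We first show that $b>0$. Let $Z=Re^{i\theta}$ and $\tilde Z=Re^{-i\theta}$. For a chord, the quotient of the increments of $Z$ and $\tilde Z$ is $e^{2i\phi}$, where $\phi$ is its direction. The reflection law says that the product of these quotients for two successive chords is the square of the quotient for the tangent.

This identity extends holomorphically, so we may restrict it to the invariant plane $\tilde y=0$. Put $y=u^p$. Up to constant factors that cancel, $Z=u-u^{p+1}$ and $\tilde Z=u^{-1}-u^{p-1}$. The quotient for the chord from $u$ to $u_1$ is $-uu_1e^{-\Lambda(u,u_1)}$, where, with $Q=\sum_{l=1}^{p-1}u^{p-l}u_1^l$,

$$
\Lambda=\ln\frac{1+Q}{1-Q-u^p-u_1^p}
=2\,{\rm artanh}\,Q-\ln\Big(1-\frac{u^p+u_1^p}{1-Q}\Big)=\sum_{k,l}c_{kl}\,u^ku_1^l. \tag{6}
$$

The second expression shows that **every $c_{kl}$ is non-negative**. Only terms with $p\mid k+l$ occur. Differentiating at $u_1=0$ gives $c_{np-1,1}\ge1$ for all $n\ge1$. For three successive collisions, the reflection law becomes

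$$
\ln\frac{u_j^2}{u_{j+1}u_{j-1}}=\sum_{k,l}c_{kl}\,u_j^k\,\big(2u_j^l-u_{j+1}^l-u_{j-1}^l\big). \tag{7}
$$

Insert $u_j=U(\eta)$ and $u_{j\pm1}=U(\zeta^{\pm1}\eta)$, where $U(\eta)=\eta\exp\sum_{n\ge1}\psi_n\eta^{np}$. Let $f_n$ be the coefficient of $\eta^{np}$ on the right of (7). It depends only on $\psi_1,\dots,\psi_{n-1}$, and we set

$$
\psi_n=\frac{f_n}{4\sin^2(np\alpha_0)},\qquad 1\le n<N. \tag{8}
$$

The second difference multiplies $\eta^k$ by $4\sin^2(k\alpha_0)\ge0$. By induction, all contributions to $f_n$ are non-negative. Keeping only the one from $c_{np-1,1}$ gives $f_n\ge4\sin^2\alpha_0$ for $n\le N$. In particular, $\psi_n>0$ for $n<N$.

To relate $f_N$ to $b$, let $\mathcal C$ multiply $u$ by $e^{\Psi(I,y)}$ on the plane $\tilde y=0$, so that $\Psi(I,0)=0$. Follow the orbit of $G$ through $(I,y)=(0,w)$ one step in each direction. Apart from the rotation, $I$ and $\theta$ change by $O(w^N)$. By (5), the second difference of $-i\theta$ is $\nu ab\,w^N+O(w^{N+1})$. These changes affect $\Psi$ and the right side of (7) only at order $w^{N+1}$. Comparing powers of $w$ in (7) gives

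$$
\Psi(0,w)=\sum_{n<N}\psi_nw^n+O(w^N),\qquad \nu ab=f_N>0. \tag{9}
$$

We now describe the resonance generated by $H$. It has a saddle at $x=\pi$, $I=I_*=O(\delta)$, with energy $H_*$. Put $J=I-I_*$ and $\sigma=2\delta^{N/2}\cos(x/2)$, so that $\sigma^2=V+2\delta^N$. Then

$$
H-H_*=\tfrac12aJ^2(1+\cdots)-b\sigma^2(1+\cdots),
$$

where the dots are holomorphic in $(J,\sigma^2,\delta)$ and vanish at the origin. On the upper separatrix, $J$ is therefore a holomorphic function of $(\sigma,\delta)$, and

$$
\dot x=\frac{\kappa\sigma}{1+\frac12\ell\kappa\sigma+O(\sigma^2)}, \tag{10}
$$

with $\kappa$ and $\ell$ analytic in $\delta$. At $\delta=0$, Eq. (5) gives $\kappa\sigma/\dot x=1-2a_3I/(3a)+\cdots$, with $b_1$ cancelling. Hence

$$
\kappa(0)=\nu\sqrt{2ab}=\sqrt{2\nu f_N},\qquad \ell(0)=-\frac{4a_3}{3\nu a^2}=\frac{\cot\alpha_0}{3\nu}.
$$

The exponent of the saddle is $h=\kappa\delta^{N/2}$. We use $h$ in this sense during the proof. It will be seen to differ from the true exponent by an arbitrarily high power of $h$, which affects neither (1) nor (2).

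Let $W^0(t)$ be the separatrix solution with $x(0)=0$. Introduce the pendulum time $s$ by $dx/ds=2h\cos(x/2)$, $s(0)=0$, and put $\tau=\pi/(2h)-is$. Then $e^{ix/2}=\cot(h\tau/2)$ and $\sigma=2h/(\kappa\sin h\tau)$. Equation (10) gives $t=s+\ell x/2+\int_0^sO(\sigma^2)\,ds$. In the lower half plane this reads

$$
t+iT=i\tau+i\ell\ln\Big(\frac2h\tan\frac{h\tau}2\Big)+O(1/\tau),\qquad T=\frac{\pi}{2h}+\ell\ln\frac2h. \tag{11}
$$

The upper half plane follows by conjugation.

Let $d(t)$ be the distance from $t$ to $\{\pm iT\}$. For fixed $L$ and large $M$, Eq. (11) keeps $|\tau|$ comparable to $d$ in the lower half of the rectangle $|{\rm Re}\,t|\le L/h$, $|{\rm Im}\,t|\le T-M$. Hence $\sigma$ stays small and $W^0$ continues holomorphically to the whole rectangle. There $|\sigma|$, $|J|$ and $|\dot x|$ are comparable to $1/d$, and $y,\tilde y=O(d^{-2/N})$.

Near $W^0$ we use coordinates $(t,E)$, defined by $x=x(t)$ and $E=H-H_*$. They are valid for $|E|\le cd^{-2}$ with $c$ small, and in them the flow is $\dot t=1+O(d^2E)$, $\dot E=0$. For $K$ large, (4) shows that $F=G^N$ acts as

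$$
t\mapsto t+N+O(d^2|E|+d^{-16}),\qquad E\mapsto E+O(d^{-16}). \tag{12}
$$

The true manifolds stay close to $W^0$. To see this, use the variables $(x,J/h)$ on a fixed complex neighbourhood of the saddle. Both $F$ and $\Phi^N$ are the identity plus $Nh$ times a field converging to that of the pendulum. They differ by as high a power of $h$ as we wish. By the implicit function theorem, so do their fixed points and their exponents $h'$ and $h$.

The local unstable manifold is the power series solving $F(P(\eta))=P(e^{Nh'}\eta)$. At order $\eta^k$, $k\ge2$, this equation requires the inverse of $(e^{kNh'}-DF)/h$, which is bounded uniformly in $k$ and $h$. Thus $P$ is the fixed point of a contraction among absolutely convergent series on a small disc independent of $h$. It too differs from its counterpart for $\Phi^N$ by an arbitrarily high power of $h$.

Taking $\eta$ proportional to $e^{h't}$ gives a parametrisation $W^-=(t^-,E^-)$ with $F(W^-(t))=W^-(t+N)$. For $L$ large, it lies within $O(h^{16})$ of $(t,0)$ at the left end of the rectangle. We iterate (12), using $\sum_{n\ge0}d(t-nN)^{-k}=O(d(t)^{1-k})$ for $k>1$. Induction gives

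$$
E^-(t)=O(d^{-15}),\qquad t^-(t)-t=O(d^{-12})\qquad({\rm Re}\,t\le10N). \tag{13}
$$

A real shift of the parameter by $O(h^{12})$ makes $t^-(0)=0$. The stable manifold of the next saddle is $W^+(t)=SW^-(-t)$, and $W^+(0)=W^-(0)$.

We can now prove (i). At $\theta=0$ the upper and lower manifolds pass through $J\simeq\pm2h/(\nu a)$. The change $\mathcal C$ is $C^1$-close to the identity and $\partial\alpha/\partial I\simeq a/2$, so $\Delta\ge(2+o(1))h/\nu$.

For the opposite bound, take any fixed annulus of rotating pendulum orbits in the plane $(x,J/h)$. In action–angle variables, $F$ is the exact symplectic map $(\varphi,A)\mapsto(\varphi+h\Omega(A)+o(h),A+o(h))$, with analytic remainders and $\Omega'\neq0$. By Moser's small twist theorem [22], such a map has invariant spanning curves for all small $h$. These curves confine the layer, and the annuli may be chosen arbitrarily close to the separatrices. This proves (1).

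We turn to the splitting. Let $D=(D_1,D_2)=W^+-W^-$ in the coordinates $(t,E)$. Put $\nabla D(t)=D(t+N)-D(t)$, $\rho=T-|{\rm Im}\,t|$ and $\mu=2\pi/N$. For bounded ${\rm Re}\,t$, Cauchy estimates applied to (12) and (13) give

$$
|\nabla D_1|\le C\big(\rho^{2}|D_2|+\rho^{-12}|D_1|\big),\qquad |\nabla D_2|\le C\rho^{-12}\big(|D_1|+|D_2|\big). \tag{14}
$$

The constants $C$ are independent of $h$ and $M$. Since $F^{-1}=SFS$, the right sides may be evaluated at either $t$ or $t+N$.

For $|{\rm Re}\,t|\le N/2$, consider the kernel

$$
\mathsf K(t',t)=\frac1{2iN}\Big[\cot\frac{\pi(t'-t)}N-\cot\frac{\pi t'}N\Big].
$$

Integrate $\mathsf KD$ around the rectangle with vertical sides ${\rm Re}\,t'=({\rm Re}\,t\pm N)/2$ and horizontal sides $\rho=\rho_0$. The kernel is $N$-periodic and $D(0)=0$, so

$$
D(t)=\int_{\rm left\ side}\mathsf K\,\nabla D\,dt'+\int_{\rm horizontal\ sides}\mathsf K\,D\,dt', \tag{15}
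$$

where the left side is traversed upward. For $\rho(t)\ge\rho_0+1$, the kernel on the contour satisfies $|\mathsf K|\le C\min\{1,e^{\mu(\rho(t')-\rho(t))}\}$.

Let $A_1=\sup\rho^{-3}e^{\mu\rho}|D_1|$ and $A_2=\sup e^{\mu\rho}|D_2|$, both taken over $|{\rm Re}\,t|\le N/2$, $\rho\ge M$. We use (15) with $\rho_0=M$, and (13) for $\rho\le M+1$. With $C_M$ independent of $h$,

$$
A_2\le C_M+CM^{-8}(A_1+A_2),\qquad A_1\le C_M+CA_2+CM^{-11}A_1 .
$$

For $M$ large both suprema are therefore bounded:

$$
D_1=O(\rho^3e^{-\mu\rho}),\qquad D_2=O(e^{-\mu\rho}),\qquad \nabla D_2=O(\rho^{-9}e^{-\mu\rho}). \tag{16}
$$

By (14), these bounds extend to the wider strip $|{\rm Re}\,t|\le5N$.

The leading coefficient comes from the neighbourhood of $-iT$. Put $t=-iT+z$ and let $h\to0$ at fixed $z$, so that $\rho={\rm Im}\,z$ and $d=|z|$. The integral leading to (11) converges by dominated convergence. Thus $W^0$ and the coordinates converge locally uniformly to objects in the plane $\tilde y=0$. The limit of $W^0$ has $I=I(z)=O(1/z)$ and $y=w(z)$, where

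$$
w=\big(2/\kappa(0)\tau\big)^{2/N},\qquad -iz=\tau+\ell(0)\ln\tau+O(1/\tau). \tag{17}
$$

By (13) and Montel's theorem, $W^-$ has limit points. The difference $(X_1,X_2)$ of two such limits is $O(|z|^{-12})$ and obeys (14) with $|z|$ in place of $\rho$. Sum these inequalities from ${\rm Re}\,z=-\infty$. The result bounds $\sup|X_1|+\sup|z^4X_2|$ by $C/M$ times itself, so it is zero. Hence $W^-$ converges, and by symmetry so does $W^+$. We keep the same letters for the limits, which also satisfy (14) and (16).

Define the Stokes constant

$$
\vartheta=\lim_{\rho_0\to\infty}\frac1N\int_{r+i\rho_0}^{r+N+i\rho_0}D_2(z)\,e^{-i\mu z}\,dz. \tag{18}
$$

The derivative of the integral with respect to its starting point is $e^{-i\mu z}\nabla D_2$. By (16), the limit exists, does not depend on $r$, and is approached with error $O(\rho_0^{-8})$.

Now use (15) for bounded $t$ and a large fixed $\rho_0$. The left side contributes $O(\rho_0^{-8}e^{-\mu T})$ to $D_2$. On the bottom side, where $t'=-iT+z$,

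$$
\mathsf K=N^{-1}e^{-\mu T}e^{-i\mu z}(e^{i\mu t}-1)+O(e^{-2\mu(T-\rho_0)}).
$$

The top side gives the conjugate term. Letting $h\to0$ and then $\rho_0\to\infty$, we find that $e^{\mu T}D_2$ tends to $\vartheta(e^{i\mu t}-1)+\bar\vartheta(e^{-i\mu t}-1)$. Reversibility makes $D_2$ odd, so $\vartheta$ is imaginary and

$$
D_2(t)=e^{-\mu T}\big[2i\vartheta\sin\mu t+o(1)\big]. \tag{19}
$$

This holds on a complex neighbourhood of $[-N,N]$, so it may be differentiated.

By (13) and (16), the two manifolds are graphs over $t$ whose distance in $E$ is $D_2+O(h^{12}D_1)$. This distance also has the form (19). The area element is $(1+o(1))\,dt\,dE$. **If $\vartheta\ne0$**, the intersections are transversal and

$$
\mathcal A_+\simeq\frac{2N|\vartheta|}{\pi}e^{-\mu T}\simeq\frac{2N|\vartheta|}{\pi}\Big(\frac h2\Big)^{\beta}e^{-\pi^2/(Nh)},
$$

because $\mu\ell(0)=\beta$ and $\delta\ln h\to0$. The transversal connections form a cycle, so the Smale–Birkhoff theorem gives a horseshoe.

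It remains to prove that $\vartheta\neq0$. We first record what $\vartheta=0$ would imply. For the limit functions, (15) holds on the half strip ${\rm Im}\,z'\ge\rho_0$ with kernel $N^{-1}(e^{i\mu(z'-z)}-1)^{-1}$. Taking $\rho_0=\rho/2$ gives $D_2=e^{i\mu z}[\vartheta+O(\rho^{-8})]$. If $\vartheta=0$, then (14) gives $\nabla D_1=O(\rho^{-6}e^{-\mu\rho})$. A second use of the formula, with $\rho_0=M$, yields

$$
\vartheta=0\ \Longrightarrow\ D_1=O(e^{-\mu\rho}),\qquad D_2=O(\rho^{-8}e^{-\mu\rho}). \tag{20}
$$

We shall show that the positivity in (7) forbids such fast decay.

Let $u_j^\pm(z)$ be the $u$-coordinate of the point $B^j\mathcal CW^\pm(z-j)$, which is $N$-periodic in $j$. By (4) and (13), the $p$th root can be chosen so that

$$
u_j^\pm(z)=\zeta^jw^{1/p}\exp\big[\Psi(I,\lambda^jw)+O(|z|^{-12})\big]. \tag{21}
$$

The functions $u_{j-1}(z-1)$, $u_j(z)$ and $u_{j+1}(z+1)$ satisfy (7). Put $v_j=-i\,\partial_zu_j/u_j$. Since $\zeta^{-j}u_j$ is $N$-periodic in $j$, we can expand

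$$
u_j=\sum_{r=0}^{N-1}\zeta^{(1+rp)j}u^{(r)},\qquad v_j=\sum_{r=0}^{N-1}\zeta^{rpj}v^{(r)} .
$$

Let $e_r$ be the coefficient of $w^r$ in $\exp\sum\psi_nw^n$. It is positive for $r<N$. By (9), (17) and (21), as $z\to\infty$,

$$
u^{(r)}\sim e_rw^{r+1/p},\qquad v^{(0)}\sim\frac{2}{\nu(-iz)},\qquad v^{(r)}\sim\frac{2r\psi_rw^r}{N(-iz)}\quad(r\ge1).
$$

Thus each of these $2N$ components $g$ is asymptotic to $c(-iz)^{-\gamma}$ with **$c>0$** and $0<\gamma\le4$. The asymptotics may be differentiated, because the explicit part of (21) is holomorphic in a sector wider than the half plane and the remainder is negligible. By (16), $g^+-g^-=O(\rho^Ce^{-\mu\rho})$ near the imaginary axis.

For each component define

$$
\hat g(\xi)=\frac1{2\pi i\xi}\int_\Pi \partial_zg(z)\,e^{-i\xi z}\,dz,\qquad \xi<\mu. \tag{22}
$$

The contour $\Pi$ runs from $i\rho_0-\infty$ to $i\rho_0$ and up to $i\infty$, using $g^-$. It returns to $i\rho_0$ and continues to $i\rho_0+\infty$, using $g^+$. The two vertical integrands are combined before integration. The integral converges absolutely and does not depend on $\rho_0$. It has three properties.

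(a) The function $\hat g$ vanishes for $\xi<0$, as one sees by letting $\rho_0\to\infty$. It is continuous on $(0,\mu)$. It is real, because reversibility and complex conjugation give $\overline{g^+(z)}=g^-(-\bar z)$.

(b) As $\xi\to0^+$, $\hat g(\xi)\sim c\,\xi^{\gamma-1}/\Gamma(\gamma)$. To see this, take $\rho_0=1/\xi$, rescale $z$ by $\xi$, and use dominated convergence. The vertical part is exponentially small.

(c) For every $0<\mu'<\mu$ and ${\rm Re}\,z\ge1$,

$$
g^+(z)=\int_0^{\mu'}\hat g(\xi)\,e^{i\xi z}\,d\xi+O(e^{-\mu'{\rm Im}\,z}). \tag{23}
$$

Indeed, for $\rho_0>{\rm Im}\,z$, Fubini's theorem gives

$$
\int_{-\infty}^{\mu'}i\xi\,\hat g\,e^{i\xi z}d\xi=\frac1{2\pi i}\int_\Pi\partial_zg(z')\,\frac{e^{i\mu'(z-z')}}{z-z'}\,dz' .
$$

Lowering $\rho_0$ to a fixed height picks up the residue $\partial_zg^+(z)$ and leaves $O(e^{-\mu'{\rm Im}\,z})$. Integration from $z+i\infty$ gives (23).

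Regard $\hat u$ and $\hat v$ as functions of $(n,\xi)\in\mathbb Z_q\times(0,\mu)$, where $n$ labels the character $\zeta^{nj}$. They are supported on $n\in1+p\mathbb Z_q$ and $n\in p\mathbb Z_q$, respectively. Products become convolutions $*$ in both variables. The second difference in (7) becomes multiplication by

$$
\Sigma(n,\xi)=4\sin^2(n\alpha_0+\xi/2)\ge0 .
$$

Insert (23) into $-i\partial_zu=vu$ and into the $z$-derivative of (7). The series of convolutions converges in $L^1(e^{-\rho\xi}d\xi)$ for large $\rho$. A Laplace transform that is $O(e^{-\mu'\rho})$ as $\rho\to\infty$ has a density vanishing almost everywhere on $(0,\mu')$, by the Phragmén–Lindelöf principle. Since $\mu'$ is arbitrary, almost everywhere on $(0,\mu)$,

$$
\xi\,\hat u=\hat v*\hat u,\qquad \Sigma\,\hat v=\xi\sum_{k,l}c_{kl}\,\hat u^{*k}*\big(\Sigma\,\hat u^{*l}\big). \tag{24}
$$

By (b), all components of $\hat u$ and $\hat v$ are positive for small $\xi$. Suppose that one of them first vanishes at $\xi_*<\mu$. On $(0,\xi_*)$ every term of the series in (24) is non-negative. Keeping only the term with $c_{2p-1,1}\ge1$ gives

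$$
\Sigma\,\hat v\ \ge\ \xi\,\hat u^{*(2p-1)}*(\Sigma\,\hat u). \tag{25}
$$

Both sides are continuous, so (25) holds at $\xi_*$. There its right side is strictly positive for every $n\in p\mathbb Z_q$, since $\Sigma$ has only isolated zeros. Hence all components of $\hat v$ are positive at $\xi_*$. By the first equation in (24), so are those of $\hat u$. This is a contradiction. Positivity and (25) therefore hold on all of $(0,\mu)$.

Because $\lambda$ is a primitive $N$th root of unity, there is an $n\in p\mathbb Z_q$ with $\zeta^n=e^{-i\mu}$. For this $n$, $\Sigma=4\sin^2[(\mu-\xi)/2]$. The right side of (25) stays above a positive constant as $\xi\to\mu$, as one sees by restricting the convolution integral to $[\mu/3,\mu/2]$. Therefore

$$
\hat v(n,\xi)\ge c\,(\mu-\xi)^{-2}\qquad\text{as }\xi\to\mu^-,\quad c>0.
$$

If $\vartheta$ were zero, (20) and Cauchy estimates would give $\partial_z(v^+-v^-)=O(e^{-\mu\rho})$ on the imaginary axis. Then (22) would give $\hat v=O((\mu-\xi)^{-1})$, contradicting the last bound. Hence $\vartheta\ne0$, and the theorem is proved. ∎

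We close with the consequences for the transition. When $q$ divides $p$, Eq. (7) gives $f_1=8\sum_{l<p}\sin^2(l\alpha_0)=4p$. All these first-order resonances have the same width, $\Delta\simeq4\sqrt\epsilon$. They include the layer studied in Ref. [1], with $p=2$ and $m/q=1/2$, for which

$$
\Delta\simeq4\sqrt\epsilon,\qquad \mathcal A_\pm\simeq\Theta\,\exp\Big(-\frac{\pi^2}{4\sqrt\epsilon}\Big),\qquad\Theta>0 .
$$

For the diameters of an oval with odd $p$, the recursion gives $\psi_1=p$ and $f_2=4p^3$, so $\Delta\simeq2p\epsilon$. More generally, taking $q=pN$ shows that every exponent $N/2$ with $N\ge2$ occurs in every oval. The response $\Delta/\epsilon$ diverges only when $q$ divides $p$. Thus the exponent $1/2$ is universal among first-order resonances and fails at all the others. The flux vanishes faster than any power of $\epsilon$ at every resonance, so this measure of chaos has no finite critical exponent.

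The width $\Delta$ is a geometric quantity, whereas $\omega_{\rm rms,sat}$ is a time average, and we have not determined the asymptotics of the latter. As noted in Ref. [3], confinement bounds it by a multiple of $\max|\alpha-\pi/2|$. In the diameter layer it is therefore $O(\sqrt\epsilon)$ for even $p$ and $O(\epsilon)$ for odd $p$. The second bound excludes the exponent $1/2$ for that observable too. The range of $\epsilon$ in the theorem depends on $p,m,q$, and we have no closed form for $\Theta_\pm$. The Cartesian monomial tables discussed in Ref. [5] are not covered.

The argument has four steps: (1) reduce the resonance to a pendulum; (2) restrict the dynamics to a complex plane where only one harmonic survives; (3) write the equation of motion there with non-negative coefficients; and (4) carry this positivity from the resonant coefficient to the Stokes constant. The third step is the one that uses the shape of the table. It is the property to look for in other nearly integrable systems.

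---

[1] E. D. Leonel, M. A. M. de Almeida, J. P. Tarigo, A. C. Marti and D. F. M. Oliveira, EPL **155**, 20002 (2026); arXiv:2602.17802.

[2] E. D. Leonel, M. A. M. de Almeida, J. P. Tarigo, A. C. Marti and D. F. M. Oliveira, Phys. Rev. E **113**, 054220 (2026).

[3] M. A. M. de Almeida and E. D. Leonel, arXiv:2612.25013.

[4] R. Ramírez-Ros, Physica D **214**, 78 (2006).

[5] C. E. Koudjinan and R. Ramírez-Ros, Ergodic Theory Dyn. Syst. **46**, 514 (2026); arXiv:2503.07488.

[6] E. Fontich and C. Simó, Ergodic Theory Dyn. Syst. **10**, 295 (1990).

[7] V. F. Lazutkin, VINITI preprint 6372-84 (1984); J. Math. Sci. **128**, 2687 (2005).

[8] V. G. Gelfreich, Commun. Math. Phys. **201**, 155 (1999).

[9] I. Baldomá, D. Gil-Rams and P. Martín, arXiv:2611.19842.

[10] I. Baldomá, E. Fontich, M. Guardia and T. M. Seara, J. Differential Equations **253**, 3304 (2012).

[11] M. Guardia, Discrete Contin. Dyn. Syst. **33**, 2829 (2013).

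[12] I. Baldomá, A. Florio, M. Leguil and T. M.-Seara, arXiv:2605.19897.

[13] R. Ramírez-Ros, Physica D **210**, 149 (2005).

[14] R. S. MacKay, J. D. Meiss and I. C. Percival, Physica D **13**, 55 (1984).

[15] J. M. Greene and I. C. Percival, Physica D **3**, 530 (1981).

[16] V. Hakim and K. Mallick, Nonlinearity **6**, 57 (1993).

[17] Yu. B. Suris, Nonlinearity **7**, 1225 (1994).

[18] V. Gelfreich and D. Sauzin, Ann. Inst. Fourier **51**, 513 (2001).

[19] A. Gulkanov, arXiv:2611.40132.

[20] C. Simó and A. Vieiro, Nonlinearity **22**, 1191 (2009).

[21] F. Takens, *Forced oscillations and bifurcations*, Comm. Math. Inst. Rijksuniv. Utrecht **3**, 1 (1974).

[22] J. Moser, Nachr. Akad. Wiss. Göttingen Math.-Phys. Kl. II, 1 (1962).
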